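\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{con}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\gA}{\mathfrak{A}}
\newcommand{\gB}{\mathfrak{B}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\en}{\mathsf{E}}
\newcommand{\Rep}{\operatorname{Rep}}
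\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Mob}{\operatorname{M\ddot{o}b}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title{Continuous tensor categories from conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the representations of every conformal net form a balanced continuous tensor category, as conjectured by Mar\'in-Salvador. No rationality, finite index or type I assumption is made. To each net we attach a separable C*-algebra with the same representations, together with a comultiplication, an associator, an $R$-matrix and a twist that implement the balanced tensor structure. The proof rests on a new energy estimate: on a half circle, a state of mean energy $E$ in an arbitrary representation agrees with a state of mean energy at most $2E$ in the vacuum representation. We obtain it in the standard form of a local algebra, and one step resembles the anticommutator argument for odd fields of Carpi and Gaudio. It follows that fusion respects weak containment and that the sectors with bounded lowest weight form a quasi-compact space.
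\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In algebraic quantum field theory, the charges of a model are described by the representations of its net of local observables. The Doplicher--Haag--Roberts (DHR) theory \cite{DHR71} explains how charges are composed and exchanged. For a conformal net $\A$ on the circle, it makes the category $\Rep(\A)$ of locally normal representations into a braided tensor category \cite{FRS89,GF93,Gui21}, which is balanced by the rotation of angle $2\pi$, see \cite{GL96,MS26a}. If $\A$ is completely rational, then $\Rep(\A)$ is controlled by a unitary modular tensor category \cite{KLM01}. In this case the sectors behave much like the representations of a finite group.

Many basic models are not of this kind. The $\mathrm{U}(1)$-current net \cite{BMT88} and the Virasoro nets with $c\geq1$ \cite{Car04,Wei17} have a continuum of sectors. Further non-rational examples come from the $W$-algebra nets of \cite{CG25}. For such nets the product of two sectors may be a direct integral, and a better comparison is with the unitary representations of a locally compact group $G$. These are the representations of the group C*-algebra $C^*(G)$. This algebra provides the Fell topology, and its comultiplication shows that the tensor product is continuous.

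Mar\'in-Salvador \cite{MS25} axiomatized this situation. A \emph{continuous tensor category} is an algebra object in the bicategory of separable C*-algebras and C*-correspondences. In \cite{MS26b} he conjectured that $\Rep(\A)$ is a balanced continuous tensor category for every conformal net $\A$. For completely rational nets this follows from \cite{KLM01}. In \cite{MS26b} it is proved for the $\mathrm{U}(1)$-current net, and the $\mathbb{Z}_2$-fixed point subnet is described as an equivariantization of a continuous crossed braided category. In these cases the argument goes through a classification of the sectors and a computation of their fusion. As observed in \cite{MS26b}, the universal C*-algebra of the net does not answer the question, because it has many representations that are not locally normal. Its locally normal quotient, and in the completely rational case an ideal of compact operators in it, are studied in \cite{CCHW13}.

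In this article we prove the conjecture for all conformal nets (Theorem \ref{theo:main}). We construct a separable C*-algebra $\gB$ whose representations are exactly the locally normal representations of $\A$. The fusion is given by a comultiplication $\gB\to M(\gB\otimes_{\max}\gB)$, which is coassociative up to a unitary multiplier, and the braiding and the twist are given by unitary multipliers too. Thus every conformal net has a C*-algebraic quasi-quantum group symmetry, of the kind proposed by Mack and Schomerus \cite{MaSc92} for rational models. No knowledge of the sectors is required.

The obstacle is analytic: one has to know that local normality is uniform over all representations once the energy is bounded. One step of our proof resembles the argument that Carpi and Gaudio use to prove the strong graded locality of minimal $W$-algebras, see \cite[Proposition 2.3]{CG25}. There, an odd operator $b$ is estimated through the even operator $b^*b+bb^*$, by discarding one of the two positive summands. We work with a vector $\xi$ of an arbitrary representation, in place of a mode of an odd field. In the standard form of a local algebra, $\xi$ and its conjugate are the off-diagonal entries of a Hermitian matrix $\zeta$, and symbolically
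\[
\zeta=\begin{pmatrix}0&\xi^*\\ \xi&0\end{pmatrix},\qquad
|\zeta|=(\xi^*\xi+\xi\xi^*)^{\frac12}=\begin{pmatrix}|\xi|&0\\0&|\xi^*|\end{pmatrix}.
\]
The upper left corner is the vacuum representation. We show that the conformal energy does not increase when $\zeta$ is replaced by $|\zeta|$, and then we discard the lower right corner. The result is Theorem \ref{theo:energy}, which transfers $\frac12$-th order energy bounds from the vacuum to all representations with a uniform constant.

Several ingredients have a history. The passage to absolute values is the Beurling--Deny criterion, or abstract Kato inequality, see \cite{Sim77}, and \cite{Cip97} for standard forms. The links between modular theory, conjugate sectors and the conformal Hamiltonian go back to \cite{GL92,Lon97,BDL07}. Our algebra $\gB$ is a crossed product host in the spirit of \cite{GN14}. For the tensor product we use amplimorphisms \cite{SV93} and the universal localizing map of a split inclusion \cite{BDL86}.

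The plan is the following. Section \ref{sec:prel} fixes the notation and lists the results that we quote. Section \ref{sec:energy} contains the energy estimate. In Section \ref{sec:algebra} we construct $\gB$ and identify its correspondences. In Section \ref{sec:tensor} we develop the DHR theory with coefficients in a C*-algebra and prove the conjecture. Section \ref{sec:sectors} gives some consequences for the space of sectors.

\section{Preliminaries}\label{sec:prel}

Unless otherwise stated, Hilbert spaces and C*-algebras are separable and Hilbert modules are countably generated. Scalar products $(\cdot|\cdot)$ are linear in the second variable.

\subsection{Conformal nets}

Let $\J$ be the set of \emph{intervals} of $S^1$, that is of non-empty, non-dense, open arcs. We write $I'$ for the interior of $S^1\setminus I$, and $I\Subset K$ if $\overline I\subset K$. The upper and lower half circles are $I_+$ and $I_-$, and $j$ is the reflection $z\mapsto\overline z$.

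Throughout, $\A$ is an irreducible local conformal (that is, diffeomorphism covariant) net on $\HH$. Its vacuum vector is $\Omega$, its representation of the M\"obius group $\Mob(S^1)$ is $U$, and its conformal Hamiltonian is $L_0$. We put $M:=\A(I_+)$ and denote by $\Delta$ and $J$ the modular operator and conjugation of $(M,\Omega)$. We quote the following facts.
\begin{itemize}
\item[(A1)] Each $\A(I)$ is a type III factor and $\A(I)'=\A(I')$. If $I$ is a union of intervals $I_k$, then $\A(I)=\bigvee_k\A(I_k)$. See \cite{BGL93,GF93,FJ96}.
\item[(A2)] $J\A(I)J=\A(jI)$ and $JU(g)J=U(jgj)$ for $g\in\Mob(S^1)$. See \cite{BGL93,GF93}.
\item[(A3)] The \emph{split property} holds \cite[Theorem 5.4]{MTW18}: if $I\Subset K$, there is a unitary $u:\HH\otimes\HH\to\HH$ with $u(x\otimes y)u^*=xy$ for all $x\in\A(I)$ and $y\in\A(K')$.
\item[(A4)] The eigenspaces of $L_0$ are finite-dimensional. This is sometimes part of the definition, as in \cite{HT25}. It is automatic by \cite[Theorem B]{HT26}.
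\end{itemize}

The \emph{natural cone} $\PP$ is the closure of $\{xJx\Omega\mid x\in M\}$. It is self-dual, and it is invariant under $xJxJ$ for $x\in M$. Every $\zeta\in\HH$ with $J\zeta=\zeta$ has a unique decomposition $\zeta=\zeta_+-\zeta_-$ into orthogonal vectors of $\PP$, and then $M'\zeta_+\perp M'\zeta_-$. See \cite{Ara74,Haa75}. We set $|\zeta|:=\zeta_++\zeta_-$.

A \emph{representation} $\pi$ of $\A$ is a family of unital normal representations $\pi_I$ of the algebras $\A(I)$ on one Hilbert space $\HH_\pi$, compatible with the inclusions of intervals. The vacuum representation is $\pi_0$. A representation $\rho$ on $\HH$ is \emph{localized} in $I$ if $\rho_{I'}=\id$. By (A1), every non-zero representation is unitarily equivalent to one localized in any given interval, and localized representations can be composed. A \emph{sector} is an equivalence class of irreducible representations. We need two facts on covariance.
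\begin{itemize}
\item[(R1)] There is a unique strongly continuous unitary representation $U_\pi$ of the universal cover of $\Mob(S^1)$, with values in $\bigvee_I\pi_I(\A(I))$, such that $\Ad U_\pi(g)\circ\pi_I=\pi_{gI}\circ\Ad U(g)$. Its generator of rotations $L_0^\pi$ is positive. See \cite{DFK04,Wei06}.
\item[(R2)] Let $I_1,\dots,I_n\in\J$ cover $S^1$. On a neighborhood of the identity of $\Mob(S^1)$ there are strongly continuous maps $w_k$, with unitary values in $\A(I_k)$, such that
\[
U_\pi(g)=\pi_{I_1}(w_1(g))\cdots\pi_{I_n}(w_n(g))
\]
for every $\pi$. This is how $U_\pi$ is constructed in \cite{DFK04}, see also \cite[Section 2]{Gui21}.
\end{itemize}
By (R2), an intertwiner from $\pi$ to $\pi'$ also intertwines $U_\pi$ and $U_{\pi'}$. For $\xi\in\HH_\pi$ we put
\[
\en_\pi(\xi):=\norm{(L_0^\pi)^{1/2}\xi}^2\in[0,+\infty],\qquad \en:=\en_{\pi_0}.
\]
The vector fields $\frac12(1\pm\cos\vartheta)\partial_\vartheta$ generate two translation subgroups of $\Mob(S^1)$. Their generators $P^\pi_\pm$ in $U_\pi$ are positive, and $L_0^\pi$ is the closure of $P_+^\pi+P_-^\pi$. We write $r_t$ for the rotation by $t$ and $\alpha_t:=\Ad e^{itL_0}$.

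\subsection{Continuous tensor categories}

For a Hilbert $C$-module $\E$, let $\LL(\E)$ be the C*-algebra of adjointable operators, see \cite{Lan95}. A \emph{$B$--$C$ correspondence} is a Hilbert $C$-module $\E$ with a non-degenerate $*$-homomorphism $B\to\LL(\E)$. An \emph{intertwiner} is an adjointable $B$-linear map. For C*-algebras, $\otimes$ always denotes the maximal tensor product. For Hilbert modules it denotes the corresponding exterior product.

\begin{defin}[\cite{MS25,MS26b}]\label{def:ctc}
A \emph{continuous tensor category} consists of a C*-algebra $B$, a $B$--$(B\otimes B)$ correspondence $\mathcal T$, a $B$--$\C$ correspondence $\mathbf 1$, and unitary intertwiners
\begin{gather*}
\mathcal T\otimes_{B\otimes B}(\mathcal T\otimes B)\to\mathcal T\otimes_{B\otimes B}(B\otimes\mathcal T),\\
\mathcal T\otimes_{B\otimes B}(\mathbf 1\otimes B)\to B,\qquad
\mathcal T\otimes_{B\otimes B}(B\otimes\mathbf 1)\to B
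\end{gather*}
satisfying the pentagon and triangle identities. A \emph{braiding} is a unitary intertwiner from $\mathcal T$ to its flip satisfying the hexagon identities. A \emph{balance} is a unitary intertwiner of the identity correspondence $B$ satisfying the balancing identity.
\end{defin}

These data make the non-degenerate representations of $B$ into a balanced W*-tensor category $\Rep(B)$, with product $\mathcal T\otimes_{B\otimes B}(\HH_1\otimes\HH_2)$.

\begin{con}[{\cite[Introduction]{MS26b}}]\label{con:MS}
For every conformal net $\A$, the balanced W*-tensor category $\Rep(\A)$ is equivalent to $\Rep(B)$ for some balanced continuous tensor category $B$.
\end{con}

\section{Energy bounds in charged sectors}\label{sec:energy}

Fix $I_0\Subset I_+$. If $\sigma$ is localized in $I_0$, then its \emph{conjugate} $\overline\sigma_I:=\Ad J\circ\sigma_{jI}\circ\Ad J$ is localized in $jI_0\Subset I_-$. By (A2) and the uniqueness in (R1),
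\begin{equation}\label{eq:conjugate}
U_{\overline\sigma}(g)=JU_\sigma(jgj)J,\qquad L_0^{\overline\sigma}=JL_0^\sigma J.
\end{equation}

\begin{prop}\label{prop:positivity}
Let $\sigma$ be localized in $I_0$ and let $\tau:=\sigma\overline\sigma$. Then $e^{-sL_0^\tau}\PP\subseteq\PP$ for all $s\geq0$.
\end{prop}

\begin{proof}
By the Trotter product formula, it is enough to show that $e^{-sP_\pm^\tau}$ preserves $\PP$. Let $g_t$ be the translation group with generator $P:=P_+$. Then $jg_tj=g_{-t}$, and $g_tI_+\subseteq I_+$ for $t\geq0$. For $P_-$ this inclusion holds for $t\leq0$, and the proof is the mirror image of the one below.

Put $z_t:=U_\sigma(g_t)U(g_t)^*$, and apply (R2) to the cover $I_+,I_0'$. We have $\tau=\sigma$ and $\overline\sigma=\id$ on $\A(I_+)$, while $\tau=\overline\sigma$ and $\sigma=\id$ on $\A(I_0')$. Hence, for small $|t|$ and $w_k:=w_k(g_t)$,
\[
z_t=\sigma(w_1)w_1^*,\qquad U_{\overline\sigma}(g_t)=w_1\overline\sigma(w_2),\qquad U_\tau(g_t)=\sigma(w_1)\overline\sigma(w_2).
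\]
Together with \eqref{eq:conjugate}, this gives, for small $|t|$,
\begin{equation}\label{eq:Utau}
U_\tau(g_t)=z_tU_{\overline\sigma}(g_t)=z_t\,Jz_{-t}J\,U(g_t).
\end{equation}

Let $x\in M$ and $y\in\A(I_1)$, where $I_0\subseteq I_1\Subset I_+$. By (A1) and the Kaplansky density theorem, the vectors $yJy\Omega$ obtained in this way are dense in $\PP$. As $\PP$ is self-dual, we have to show that
\[
F(t):=(xJx\Omega\,|\,e^{itP^\tau}yJy\Omega),\qquad \operatorname{Im}t\geq0,
\]
is non-negative on the imaginary axis.

Choose $\epsilon>0$ such that \eqref{eq:Utau} holds for $|t|<\epsilon$ and $g_tI_1\subseteq I_+$ for all $t>-\epsilon$. For $t>-\epsilon$, the representation $\sigma$ is the identity on both $\A(I_-)$ and $\A(g_{-t}I_-)$. By covariance, $z_t$ then commutes with $\A(I_-)$, so $z_t\in M$. Therefore
\[
a_t:=x^*z_t\,U(g_t)yU(g_t)^*\in M\qquad(t>-\epsilon).
\]
We have $a_t\Omega=v(t):=x^*e^{itP^\sigma}y\Omega$. Since $P^\sigma\geq0$, the function $v$ extends continuously to the closed upper half-plane, holomorphically in its interior, with $\norm{v(t)}\leq C:=\norm x\norm y$. For real $|t|<\epsilon$, equation \eqref{eq:Utau} gives
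\begin{equation}\label{eq:F}
F(t)=(\Omega\,|\,a_tJa_{-t}\Omega)=(Ja_{-t}^*\Omega\,|\,a_t\Omega)=(\Delta^{1/4}v(-t)\,|\,\Delta^{1/4}v(t)).
\end{equation}

We now continue the right hand side. For real $t>-\epsilon$,
\[
\norm{(1+\Delta)^{1/2}v(t)}^2=(\Omega\,|\,(a_t^*a_t+a_ta_t^*)\Omega)\leq2C^2.
\]
Let $E_n$ be the spectral projection of $\Delta$ for $[0,n]$, and let $\beta(t):=\frac12+\frac{i}{2\pi}\log(t+\epsilon)$. Then $\operatorname{Re}\beta(t)=\frac12-\frac1{2\pi}\arg(t+\epsilon)$ lies in $[0,\frac12]$. The function $(1+\Delta)^{\beta(t)}E_nv(t)$ is bounded and holomorphic in the upper half-plane. It is continuous up to $\R\setminus\{-\epsilon\}$, where its norm is at most $\sqrt2C$. By the Phragm\'en--Lindel\"of principle the same bound holds inside. Letting $n\to\infty$, we get
\[
\norm{(1+\Delta)^{\operatorname{Re}\beta(t)}v(t)}\leq\sqrt2C.
\]
On the quadrant $\operatorname{Re}t>-\epsilon$, $\operatorname{Im}t\geq0$ we have $\operatorname{Re}\beta(t)>\frac14$. So $\Delta^{1/4}E_nv(t)$ converges locally uniformly there, and its limit $w(t):=\Delta^{1/4}v(t)$ is continuous, and holomorphic in the interior.

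It follows that $(w(-\overline t)\,|\,w(t))$ is holomorphic in the half-strip $|\operatorname{Re}t|<\epsilon$, $\operatorname{Im}t>0$. By \eqref{eq:F} it has the same boundary values as $F$ on $(-\epsilon,\epsilon)$. The two functions therefore coincide, and $F(is)=\norm{w(is)}^2\geq0$ for all $s\geq0$.
\end{proof}

The next theorem is the analytic core of the paper. The vector $\zeta$ in its proof plays the role of the Hermitian odd vector in \cite{CG25}.

\begin{theo}\label{theo:energy}
Let $\pi$ be any representation of $\A$ and let $\xi\in\HH_\pi$. There is a vector $\eta\in\HH$ such that
\[
(\xi\,|\,\pi_{I_-}(x)\xi)=(\eta\,|\,x\eta)\quad\text{for all }x\in\A(I_-),\qquad \en(\eta)\leq2\,\en_\pi(\xi).
\]
\end{theo}

\begin{proof}
We may assume that $\pi=\rho_1$ is localized in $I_0$, so that $\xi\in\HH$ and $\pi_{I_-}=\id$. Put $\rho_0:=\pi_0$. Choose isometries $s_0,s_1\in\A(I_0)$ with $s_0s_0^*+s_1s_1^*=1$, and let
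\[
\sigma:=s_0\rho_0(\cdot)s_0^*+s_1\rho_1(\cdot)s_1^*,\qquad \tau:=\sigma\overline\sigma.
\]
Put $\overline s_l:=Js_lJ\in\A(jI_0)$ and $S_{kl}:=s_k\overline s_l$. The four isometries $S_{kl}$ have orthogonal ranges that span $\HH$, and $JS_{kl}J=S_{lk}$. Moreover, $S_{kl}$ intertwines $\rho_k\overline\rho_l$ with $\tau$, and hence also the corresponding conformal Hamiltonians.

Let $\gamma:=s_0s_0^*-s_1s_1^*\in M$. The unitary $\Gamma:=\gamma J\gamma J$ is a grading: $\Gamma S_{kl}=(-1)^{k+l}S_{kl}$. It preserves $\PP$. The vector
\[
\zeta:=S_{10}\xi+S_{01}J\xi
\]
is Hermitian and odd, that is $J\zeta=\zeta$ and $\Gamma\zeta=-\zeta$. By \eqref{eq:conjugate}, $\en_\tau(\zeta)=2\en_\pi(\xi)$. The uniqueness of the decomposition $\zeta=\zeta_+-\zeta_-$ gives $\Gamma\zeta_\pm=\zeta_\mp$. So $|\zeta|$ is even, that is
\[
|\zeta|=S_{00}\eta+S_{11}\eta'
\]
for some $\eta,\eta'\in\HH$.

Let $x\in\A(I_-)=M'$ and $\tilde x:=\overline s_0x\overline s_0^*\in M'$. Then $S_{kl}^*\tilde xS_{k'l'}=\delta_{kk'}\delta_{l0}\delta_{l'0}\,x$. Since $M'\zeta_+\perp M'\zeta_-$, the vectors $\zeta$ and $|\zeta|$ give the same functional on $M'$. Evaluating it on $\tilde x$, we get $(\xi|x\xi)=(\eta|x\eta)$.

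For $s>0$ put $q_s(\psi):=s^{-1}(\psi\,|\,(1-e^{-sL_0^\tau})\psi)$. This increases to $\en_\tau(\psi)$ as $s\to0$. By Proposition \ref{prop:positivity},
\[
q_s(\zeta)-q_s(|\zeta|)=4s^{-1}(\zeta_+\,|\,e^{-sL_0^\tau}\zeta_-)\geq0.
\]
Since $L_0^{\rho_1\overline\rho_1}\geq0$, we can discard the contribution of $\eta'$ and conclude that
\[
\en(\eta)\leq\en(\eta)+\en_{\rho_1\overline\rho_1}(\eta')=\en_\tau(|\zeta|)\leq\en_\tau(\zeta)=2\en_\pi(\xi).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:uniform}
For every $I\in\J$ there is a constant $C_I$ such that
\begin{equation}\label{eq:transfer}
\norm{\pi_I(x)(1+L_0^\pi)^{-1/2}}\leq C_I\,\norm{x(1+L_0)^{-1/2}}
\end{equation}
for all representations $\pi$ and all $x\in\A(I)$. In particular, if a bounded sequence $x_n\in\A(I)$ tends to $0$ strongly, then
\[
\sup_\pi\norm{\pi_I(x_n)(1+L_0^\pi)^{-1/2}}\to0.
\]
\end{cor}

\begin{proof}
Let $I=I_-$, and let $\xi,\eta$ be as in Theorem \ref{theo:energy} with $\en_\pi(\xi)<\infty$. Then $\norm\eta=\norm\xi$ and
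\[
\norm{\pi_I(x)\xi}=\norm{x\eta}\leq\norm{x(1+L_0)^{-1/2}}\big(\norm\xi^2+2\en_\pi(\xi)\big)^{1/2}.
\]
So \eqref{eq:transfer} holds with the constant $\sqrt2$.

Any other interval is of the form $gI_-$ with $g\in\Mob(S^1)$. Write $g$ as a product of two rotations and a dilation fixing $\pm1$. The dilation multiplies $P_\pm^\pi$ by $e^{\pm s}$ for some $s\in\R$. Hence $\en_\pi(U_\pi(g)^{\pm1}\xi)\leq e^{|s|}\en_\pi(\xi)$ for every $\pi$, and \eqref{eq:transfer} follows by covariance. The last statement holds because $(1+L_0)^{-1/2}$ is compact by (A4).
\end{proof}

\begin{rem}
Fix $E$ and $I$. The same argument shows that the states on $\A(I)$ given by unit vectors of energy at most $E$, in all representations together, form a relatively compact set for the norm topology. This is a compactness property of Fredenhagen--Hertel type, cf.\ \cite{BP90}, which holds uniformly over the sectors.
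\end{rem}

\section{The C*-algebra of a conformal net}\label{sec:algebra}

Choose one representation in each unitary equivalence class, and let $\iota$ be their direct sum. It acts on a Hilbert space $\HH_{\mathrm u}$ that need not be separable. Put $\bL:=\bigoplus_\pi L_0^\pi$. Let $\gA$ be the (non-separable) C*-algebra generated by the algebras $\iota_I(\A(I))$. This is the locally normal universal C*-algebra of \cite{CCHW13}. By (R2), $e^{it\bL}\in\gA$ for all $t\in\R$.

\begin{defin}
The \emph{C*-algebra of $\A$} is the norm closed linear span $\gB$ of the operators $xf(\bL)$, with $x\in\gA$ and $f\in C_0(\R)$.
\end{defin}

\begin{prop}\label{prop:B}
$\gB$ is a separable C*-algebra, it acts non-degenerately on $\HH_{\mathrm u}$, and $\gA\subseteq M(\gB)$. If a bounded sequence $x_k\in\A(I)$ tends to $x$ strongly, then
\begin{equation}\label{eq:strict}
\norm{\iota_I(x_k)b-\iota_I(x)b}\to0
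\end{equation}
for all $b\in\gB$. Moreover, $t\mapsto e^{it\bL}b$ is norm continuous for all $b\in\gB$.
\end{prop}

\begin{proof}
Put $e_n:=\exp(-\bL^2/n)$. Let $\mathfrak L$ be the closed subspace of those $b\in B(\HH_{\mathrm u})$ for which $t\mapsto e^{it\bL}b$ is norm continuous. The operator $e_n$ is the integral of $e^{it\bL}$ against a Gaussian approximate identity, and $t\mapsto e^{it\bL}e_n$ is norm continuous. Hence $b\in\mathfrak L$ if and only if $e_nb\to b$ in norm.

By Corollary \ref{cor:uniform}, $\norm{\iota_I(x_k-x)e_n}\to0$ for each $n$. So \eqref{eq:strict} holds for all $b\in\mathfrak L$. Now let $x\in\A(I)$, $b\in\mathfrak L$ and $I\Subset K$. For small $|t|$,
\[
e^{it\bL}\iota_I(x)b=\iota_K(\alpha_t(x))\,e^{it\bL}b,
\]
and $\alpha_t(x)\to x$ strongly in $\A(K)$ as $t\to0$. By \eqref{eq:strict}, $\iota_I(x)b\in\mathfrak L$. Thus $\gA\mathfrak L\subseteq\mathfrak L$. Since $f(\bL)\in\mathfrak L$ for $f\in C_0(\R)$, we get $\gB\subseteq\mathfrak L$.

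Clearly $\gA\gB\subseteq\gB$. If $b\in\gB$ and $f(\lambda)=\int k(t)e^{it\lambda}dt$ with $k$ a Schwartz function, then
\begin{equation}\label{eq:bochner}
f(\bL)b=\int k(t)\,e^{it\bL}b\,dt
\end{equation}
is a norm convergent integral in $\gB$. By density, $f(\bL)\gB\subseteq\gB$ for all $f\in C_0(\R)$, so $\gB$ is an algebra. If $b=xf(\bL)$, then $b\in\mathfrak L$ gives
\[
b^*=\lim_n b^*e_n=\lim_n\overline f(\bL)(x^*e_n)\in\gB.
\]
So $\gB$ is a C*-algebra. It is non-degenerate because $e_n\to1$ strongly, and therefore $\gA\subseteq M(\gB)$.

Finally, each interval lies in one with rational endpoints. For each of the latter choose a countable strongly dense subset of the unit ball of $\A(I)$. Applying \eqref{eq:strict} to one factor at a time, we see that the words in these elements, multiplied on the right by a countable dense set of operators $f(\bL)$, are total in $\gB$. So $\gB$ is separable.
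\end{proof}

The algebra $\gB$ classifies not only single representations, but also continuous families of them.

\begin{defin}
A \emph{representation of $\A$ over a C*-algebra $C$} is a Hilbert $C$-module $\E$ with unital $*$-homomorphisms $\pi_I:\A(I)\to\LL(\E)$ that are compatible with inclusions and \emph{continuous}: if $x_k\to x$ strongly and boundedly in $\A(I)$, then $\pi_I(x_k)e\to\pi_I(x)e$ for all $e\in\E$. With the adjointable intertwiners, these representations form a category $\Rep_C(\A)$.
\end{defin}

Thus $\Rep_\C(\A)=\Rep(\A)$. A $C$--$D$ correspondence $\mathcal X$ defines a \emph{base change} functor $(\E,\pi)\mapsto(\E\otimes_C\mathcal X,\pi\otimes1)$ from $\Rep_C(\A)$ to $\Rep_D(\A)$. By Proposition \ref{prop:B}, $(\gB,\iota)$ is an object of $\Rep_\gB(\A)$.

\begin{theo}\label{theo:universal}
Let $C$ be a C*-algebra. Extension to $M(\gB)$, followed by restriction to the local algebras, is an isomorphism from the category of $\gB$--$C$ correspondences onto $\Rep_C(\A)$. It commutes with base change. In particular, $\Rep(\gB)=\Rep(\A)$.
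\end{theo}

\begin{proof}
Let $\beta:\gB\to\LL(\E)$ be non-degenerate. By \eqref{eq:strict}, the maps $\pi_I:=\beta\circ\iota_I$ are continuous. They determine $\beta$ on $\gA$, hence on the operators $e^{it\bL}$, and hence on the operators $f(\bL)$ by \eqref{eq:bochner}. So $\pi$ determines $\beta$. The same reasoning shows that an adjointable map that intertwines the local algebras also intertwines $\gB$. The converse implication, and the compatibility with base change, are clear.

It remains to see that every $(\E,\pi)$ arises in this way. Represent $C$ faithfully and non-degenerately on a Hilbert space $H$. Then $\LL(\E)$ embeds isometrically into $B(\E\otimes_CH)$, and $\tilde\pi:=\pi\otimes1$ is an ordinary representation of $\A$. It is equivalent to a summand of $\iota$. So it defines a representation $\beta$ of $\gB$ on $\E\otimes_CH$, with $\beta(f(\bL))=f(L_0^{\tilde\pi})$.

By (R2) and the continuity of $\pi$, the unitaries $e^{itL_0^{\tilde\pi}}$ come from a one-parameter group $V_\pi(t)\in\LL(\E)$ for which $t\mapsto V_\pi(t)e$ is continuous for all $e\in\E$. For $f$ and $k$ as in \eqref{eq:bochner}, the map $e\mapsto\int k(t)V_\pi(t)e\,dt$ is adjointable and induces $f(L_0^{\tilde\pi})$. Hence $\beta(\gB)\subseteq\LL(\E)$. Moreover, $\beta(e_n)e\to e$ for all $e\in\E$, so $\beta$ is non-degenerate on $\E$. Its extension to $M(\gB)$ restricts to $\pi$, as one sees on $\E\otimes_CH$.
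\end{proof}

From now on we use the same letter for $\pi$ and $\beta$, and we put $V_\pi(t):=\pi(e^{it\bL})$. For these rotations, the covariance in (R1) and the formula in (R2) hold over any $C$. The unitary $\theta_\pi:=V_\pi(2\pi)$ is an intertwiner of $\pi$, and it is natural in $\pi$.

\section{The tensor structure}\label{sec:tensor}

By Theorem \ref{theo:universal}, the data in Definition \ref{def:ctc} are objects and morphisms of the categories $\Rep_C(\A)$. We construct them by carrying out the DHR theory in these categories. The computations are modelled on the classical ones in \cite{DHR71,FRS89,GL96}. We give them because they must hold over maximal tensor products, where they cannot be checked on product representations.

We will often use the following consequences of (A1), the Kaplansky density theorem and continuity. Two continuous homomorphisms on $\A(I)$ coincide if they agree on all sufficiently short subintervals. It is enough to check an intertwining relation on short intervals. The ranges of $\pi_I$ and $\pi_{I'}$ commute.

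\subsection{Local operators with coefficients}

Let $K\in\J$. A \emph{$K$-trivialization} of $(\E,\pi)\in\Rep_C(\A)$ is a Hilbert $C$-module $\G$ with a unitary $u:\HH\otimes\G\to\E$ such that $u(x\otimes1)=\pi_K(x)u$ for all $x\in\A(K)$.

\begin{lem}\label{lem:triv}
For every $K\in\J$ there are $K$-trivializations $u_\pi^K:\HH\otimes\E\to\E$, defined for all $C$ and all $(\E,\pi)\in\Rep_C(\A)$, that commute with base change and satisfy
\[
Tu_\pi^K=u_{\pi'}^K(1\otimes T)
\]
for every intertwiner $T$ from $\pi$ to $\pi'$.
\end{lem}

\begin{proof}
Choose $\tilde K\Supset K$ and a unitary $u$ as in (A3) for this inclusion. For $\xi\in\HH$ put $s_\xi:=u(\xi\otimes\cdot)$. This operator commutes with $\A(\tilde K')$, so $s_\xi\in\A(\tilde K)$. We have $s_\xi^*s_\eta=(\xi|\eta)1$, and $xs_\xi=s_{x\xi}$ for $x\in\A(K)$. For an orthonormal basis $(\xi_i)$ of $\HH$, the series $\sum_is_{\xi_i}s_{\xi_i}^*$ converges strongly to $1$.

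Define $u_\pi^K(\xi\otimes e):=\pi_{\tilde K}(s_\xi)e$. This map preserves the $C$-valued inner products, and it has dense range by the continuity of $\pi_{\tilde K}$. So it is unitary. The other properties can be read off from the formula.
\end{proof}

Let $\F,\F'$ be Hilbert $D$-modules. We call an adjointable map $X:\HH\otimes\F\to\HH\otimes\F'$ \emph{$K$-local} if it commutes with $x\otimes1$ for all $x\in\A(K')$. Subscripts indicate the tensor factors on which an operator acts.

\begin{lem}\label{lem:commute}
Let $X:\HH\otimes\F\to\HH\otimes\F'$ be $K$-local over $D$, and let $Y:\HH\otimes\G\to\HH\otimes\G'$ be $K'$-local over $C$. Then $Y_{12}X_{13}=X_{13}Y_{12}$ as maps from $\HH\otimes\G\otimes\F$ to $\HH\otimes\G'\otimes\F'$.
\end{lem}

\begin{proof}
Taking matrix coefficients with respect to elements of the four modules, we reduce to $\G=\G'=C$ and $\F=\F'=D$. Represent $C\otimes D$ faithfully and non-degenerately on a Hilbert space. By Haag duality and the commutation theorem for tensor products, $X_{13}\in\A(K)\,\overline\otimes\,D''$ and $Y_{12}\in\A(K)'\,\overline\otimes\,C''$. Since $C''$ and $D''$ commute, so do these two algebras.
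\end{proof}

For a $K$-local $X$ and a $K$-trivialization $u$ of $(\E,\pi)$, we define
\begin{equation}\label{eq:extend}
\pi_K(X):=(u\otimes1)X_{13}(u\otimes1)^*:\E\otimes\F\to\E\otimes\F'.
\end{equation}

\begin{lem}\label{lem:extend}
The operator $\pi_K(X)$ does not depend on $u$, and it does not change if $K$ is enlarged. The map $X\mapsto\pi_K(X)$ preserves products and adjoints, and $\pi_K(x\otimes S)=\pi_K(x)\otimes S$ for $x\in\A(K)$ and $S:\F\to\F'$. If an adjointable map $T:\E\to\E'$ intertwines $\pi_K$ and $\pi'_K$ on $\A(K)$, then
\begin{equation}\label{eq:natural}
(T\otimes1)\pi_K(X)=\pi'_K(X)(T\otimes1).
\end{equation}
\end{lem}

\begin{proof}
If $u,u'$ are $K$-trivializations of $\pi,\pi'$, then $u'^*Tu$ is $K'$-local. So \eqref{eq:natural} follows from Lemma \ref{lem:commute}. The case $T=1$ shows the independence of $u$. A trivialization for a larger interval is also one for $K$, and the rest is immediate.
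\end{proof}

\subsection{Localized objects}

An object of $\Rep_D(\A)$ is \emph{localized in $I$} if it is given on a module of the form $\HH\otimes\F$ and $\rho_{I'}(x)=x\otimes1$ for all $x\in\A(I')$. We record some simple facts.
\begin{itemize}
\item If $K\supseteq I$ and $x\in\A(K)$, then $\rho_K(x)$ is $K$-local.
\item Intertwiners between objects localized in $K$ are $K$-local.
\item If $X$ is $L$-local and $L\subseteq I'$, then $\rho_L(X)=X_{13}$, since the identity is an $L$-trivialization of $\rho$.
\item By Lemma \ref{lem:triv}, every object is unitarily equivalent to one localized in any given interval.
\end{itemize}

\begin{prop}\label{prop:compose}
Let $(\E,\pi)\in\Rep_C(\A)$, and let $(\HH\otimes\F,\rho)\in\Rep_D(\A)$ be localized in $I$. There is a unique representation $\pi\circ\rho$ on $\E\otimes\F$, over $C\otimes D$, such that
\begin{equation}\label{eq:compose}
(\pi\circ\rho)_L(x)=\pi_K(\rho_L(x))
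\end{equation}
whenever $x\in\A(L)$ and $I\cup L\subseteq K\in\J$. It has the following properties, where $\rho,\rho',\rho_1,\rho_2$ are localized in $I$.
\begin{itemize}
\item[(i)] $(\pi\circ\rho)_{I'}=\pi_{I'}\otimes1$. In particular, $\rho_1\circ\rho_2$ is localized in $I$.
\item[(ii)] If $T:\pi\to\pi'$ and $S:\rho\to\rho'$ are intertwiners, then so are $T\otimes1:\pi\circ\rho\to\pi'\circ\rho$ and $\pi_I(S):\pi\circ\rho\to\pi\circ\rho'$.
\item[(iii)] $(\pi\circ\rho)_K(X)=\pi_K(\rho_K(X))$ for all $K\supseteq I$ and all $K$-local $X$.
\item[(iv)] $(\pi\circ\rho_1)\circ\rho_2=\pi\circ(\rho_1\circ\rho_2)$, $\pi_0\circ\rho=\rho$ and $\pi\circ\pi_0=\pi$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose first that $I\cup L$ is not dense. Then an interval $K$ as in \eqref{eq:compose} exists, and the formula defines a homomorphism on $\A(L)$, which is continuous by \eqref{eq:extend}. It does not depend on $K$. Indeed, either $I\cup L$ is itself an interval, or $L\subseteq I'$ and the right hand side is $\pi_L(x)\otimes1$. These homomorphisms are compatible with inclusions.

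If $I\cup L$ is dense, then $L'\subseteq I$. Choose a unitary intertwiner $v$ from $\rho$ to an object localized in $L'$. Then $v$ is $I$-local, and $\rho_L(x)=v^*(x\otimes1)v$ for $x\in\A(L)$. Define
\[
(\pi\circ\rho)_L(x):=\pi_I(v)^*(\pi_L(x)\otimes1)\pi_I(v).
\]
This is a continuous homomorphism. By Lemma \ref{lem:extend}, it agrees with \eqref{eq:compose} on every subinterval of $L$ shorter than $I'$. Compatibility and uniqueness follow, since short intervals determine continuous homomorphisms.

Properties (i) and (ii) follow on short intervals from Lemma \ref{lem:extend}. For (iii), note that $\rho_K(X)$ is $K$-local by \eqref{eq:natural}. If $u$ and $u_1$ are $K$-trivializations of $\pi$ and $\rho$, then $(u\otimes1)(u_1)_{13}$ is a $K$-trivialization of $\pi\circ\rho$. Inserting it in \eqref{eq:extend} gives (iii). Then (iv) follows on short intervals from (iii) and the equality $(\pi_0)_K(X)=X$.
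\end{proof}

From now on we fix an interval $I$ shorter than a half circle. By Proposition \ref{prop:compose} and \eqref{eq:natural}, composition is a strictly associative and unital product of objects localized in $I$. On intertwiners it is given by $T\times S:=(T\otimes1)\rho_I(S)$, where $\rho$ is the source of $T$. In the rest of this subsection we suppress the flips of coefficient modules and of coefficient algebras, and we omit tensor factors $1$. An operator acts on $\HH$ and on the coefficient modules of the objects to which it belongs.

If $\rho_1,\rho_2$ are localized in intervals $I_1,I_2$ with disjoint closures, then
\begin{equation}\label{eq:disjoint}
\rho_1\circ\rho_2=\rho_2\circ\rho_1.
\end{equation}
Indeed, a short interval $L$ misses one of the two, say $I_1$. For $x\in\A(L)$ the operator $\rho_2(x)$ is then $I_1'$-local, and both sides send $x$ to it.

Let $\rho_1,\rho_2$ be localized in $I$. Choose a unitary intertwiner $v:\rho_1\to\tilde\rho_1$, where $\tilde\rho_1$ is localized in some $I_1\Subset I'$. Let $K$ be an interval in which $I_1$ follows $I$ counterclockwise. We define
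\begin{equation}\label{eq:eps}
\varepsilon(\rho_1,\rho_2):=\rho_{2,K}(v)^*v.
\end{equation}
By \eqref{eq:disjoint}, this is a unitary intertwiner from $\rho_1\circ\rho_2$ to $\rho_2\circ\rho_1$.

\begin{prop}\label{prop:braiding}
The unitary $\varepsilon(\rho_1,\rho_2)$ is independent of the choices and natural in both variables. For objects localized in $I$ we have
\begin{align}
\varepsilon(\rho_1,\rho_2\circ\rho_3)&=\rho_2(\varepsilon(\rho_1,\rho_3))\,\varepsilon(\rho_1,\rho_2),\label{eq:hex1}\\
\varepsilon(\rho_1\circ\rho_2,\rho_3)&=\varepsilon(\rho_1,\rho_3)\,\rho_1(\varepsilon(\rho_2,\rho_3)),\label{eq:hex2}\\
\theta_{\rho_1\circ\rho_2}&=\varepsilon(\rho_2,\rho_1)\,\varepsilon(\rho_1,\rho_2)\,(\theta_{\rho_1}\times\theta_{\rho_2}).\label{eq:balance}
\end{align}
\end{prop}

\begin{proof}
Any two choices of $I_1$ are contained in a third one, and $K$ may be taken to be the arc from the beginning of $I$ to the end of $I_1$. So we can fix $I_1$ and $K$. Let $T:\rho_1\to\rho_1'$ be an intertwiner, and let $v,v'$ be choices for $\rho_1,\rho_1'$. Then $v'Tv^*$ is $I_1$-local, so it is fixed by $\rho_2$. This says that
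\[
\rho_2(T)\,\varepsilon(\rho_1,\rho_2)=\varepsilon(\rho_1',\rho_2)\,T,
\]
and $T=1$ gives the independence of $v$. If $S:\rho_2\to\rho_2'$ is an intertwiner, then $\tilde\rho_1(S)=S$. Using \eqref{eq:natural} twice, we get
\[
S\rho_2(v)^*v=\rho_2'(v)^*Sv=\rho_2'(v)^*v\,\rho_1(S),
\]
which is the naturality in the second variable.

Formula \eqref{eq:hex1} is immediate from \eqref{eq:eps} and Proposition \ref{prop:compose}(iii). For \eqref{eq:hex2}, let $v_1,v_2$ be choices for $\rho_1,\rho_2$. Then $v_1\rho_1(v_2)$ is a choice for $\rho_1\circ\rho_2$. By \eqref{eq:natural}, the left hand side of \eqref{eq:hex2} is
\[
\rho_3(\rho_1(v_2))^*\,\varepsilon(\rho_1,\rho_3)\,\rho_1(v_2)=\varepsilon(\rho_1,\rho_3)\,\rho_1(\rho_3(v_2)^*v_2).
\]

For \eqref{eq:balance} we need a second expression for $\varepsilon$. Let $v_2:\rho_2\to\tilde\rho_2$ be a unitary intertwiner, with $\tilde\rho_2$ localized in $I_2\Subset I'$. Let $K_2$ be an interval in which $I_2$ \emph{precedes} $I$. Then
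\begin{equation}\label{eq:mirror}
\varepsilon(\rho_1,\rho_2)=v_2^*\,\rho_{1,K_2}(v_2).
\end{equation}
To see this, choose $I_1$ so that $I_2,I,I_1$ are disjoint and lie in this order in one interval. Then $\tilde\rho_2(v)=v$ and $\tilde\rho_1(v_2)=v_2$. So \eqref{eq:natural} gives $v_2\rho_2(v)^*v=v^*v_2v=\rho_1(v_2)$.

Now choose $\tilde I\Supset I$, still shorter than a half circle. Let $K_\pm$ be the union of the intervals $r_t\tilde I$ with $0\leq\pm t\leq\pi$. The unitaries $z(t):=V_{\rho_2}(t)e^{-itL_0}$ satisfy $z(t+s)=z(t)\alpha_t(z(s))$. We claim that, for $0\leq\pm t\leq\pi$, the operator $z(t)$ is $K_\pm$-local and
\begin{equation}\label{eq:cocycle}
V_{\rho_1\circ\rho_2}(t)=\rho_{1,K_\pm}(z(t))\,V_{\rho_1}(t).
\end{equation}
For small $|t|$, apply (R2) to the cover $\tilde I,I'$. It gives $z(t)=\rho_2(w_1)w_1^*$, which is $\tilde I$-local, and
\[
V_{\rho_1\circ\rho_2}(t)=\rho_1(\rho_2(w_1))\,w_2=\rho_1(z(t))V_{\rho_1}(t).
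\]
If $u$ is an $\tilde I$-trivialization of $\rho_1$, then $V_{\rho_1}(t)u(e^{-itL_0}\otimes1)$ is an $r_t\tilde I$-trivialization. Hence
\[
V_{\rho_1}(t)\rho_{1,\tilde I}(X)V_{\rho_1}(t)^*=\rho_{1,r_t\tilde I}(\alpha_t(X))
\]
for every $\tilde I$-local $X$. With the cocycle identity, this proves the claim in finitely many small steps.

Put $v_\pm:=z(\pm\pi)^*$. These are unitary intertwiners from $\rho_2$ to objects localized in $r_\pi I$. This interval follows $I$ in $K_+$ and precedes it in $K_-$. Since $e^{2\pi iL_0}=1$, we have $v_-=v_+\theta_{\rho_2}$. By \eqref{eq:cocycle} and \eqref{eq:natural},
\begin{align*}
\theta_{\rho_1\circ\rho_2}&=V_{\rho_1\circ\rho_2}(\pi)\,V_{\rho_1\circ\rho_2}(-\pi)^*
=\rho_{1,K_+}(v_+)^*\,\theta_{\rho_1}\,\rho_{1,K_-}(v_-)\\
&=\big(\rho_{1,K_+}(v_+)^*v_+\big)\big(v_+^*\rho_{1,K_-}(v_+)\big)\,\theta_{\rho_1}\,\rho_1(\theta_{\rho_2}).
\end{align*}
The two brackets are $\varepsilon(\rho_2,\rho_1)$ and $\varepsilon(\rho_1,\rho_2)$, by \eqref{eq:eps} and \eqref{eq:mirror} respectively.
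\end{proof}

\subsection{The comultiplication}

Let $u_\sigma:=u_\sigma^{I'}$ be the trivializations of Lemma \ref{lem:triv}. For $(\F,\sigma)\in\Rep_D(\A)$, the object $\hat\sigma:=u_\sigma^*\sigma(\cdot)u_\sigma$ on $\HH\otimes\F$ is localized in $I$. With $\hat T:=1\otimes T=u_{\sigma'}^*Tu_\sigma$ for $T:\sigma\to\sigma'$, we obtain an equivalence from $\Rep_D(\A)$ to the category of objects localized in $I$. We define
\[
\pi\boxtimes\sigma:=\pi\circ\hat\sigma.
\]
This representation acts on the exterior product $\E\otimes\F$, and the product of two intertwiners is simply $T\otimes S$. Consider the unitary intertwiners
\[
\phi_{\pi,\sigma}:=u_{\pi\boxtimes\sigma}^*(u_\pi\otimes1):\hat\pi\circ\hat\sigma\to\widehat{\pi\boxtimes\sigma},\qquad
\phi_0:=u_{\pi_0}^*:\pi_0\to\hat\pi_0,
\]
the first of which is natural in $\pi$ and $\sigma$. Using Proposition \ref{prop:compose}, we define natural unitary intertwiners
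\begin{align*}
a_{\pi,\sigma,\tau}&:=\pi_I(\phi_{\sigma,\tau})&&:(\pi\boxtimes\sigma)\boxtimes\tau\to\pi\boxtimes(\sigma\boxtimes\tau),\\
l_\pi&:=u_\pi&&:\pi_0\boxtimes\pi\to\pi,\\
r_\pi&:=\pi_I(u_{\pi_0})&&:\pi\boxtimes\pi_0\to\pi,\\
c_{\pi,\sigma}&:=(u_\sigma\otimes1)\,\varepsilon(\hat\pi,\hat\sigma)\,(u_\pi\otimes1)^*&&:\pi\boxtimes\sigma\to\sigma\boxtimes\pi.
\end{align*}

\begin{prop}\label{prop:coherence}
The data $(\boxtimes,\pi_0,a,l,r,c,\theta)$ satisfy the pentagon, triangle, hexagon and balancing identities, for objects over arbitrary coefficient algebras. They commute with base change in each variable.
\end{prop}

\begin{proof}
By the naturality of $u$ and by \eqref{eq:natural}, we have
\[
\hat a_{\pi,\sigma,\tau}\,\phi_{\pi\boxtimes\sigma,\tau}\,(\phi_{\pi,\sigma}\otimes1)=\phi_{\pi,\sigma\boxtimes\tau}\,\hat\pi_I(\phi_{\sigma,\tau}),
\]
because both sides equal $u^*_{\pi\boxtimes(\sigma\boxtimes\tau)}\,a_{\pi,\sigma,\tau}\,(u_\pi\otimes1\otimes1)$. In the same way,
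\begin{gather*}
\hat l_\pi\,\phi_{\pi_0,\pi}\,(\phi_0\otimes1)=1,\qquad
\hat r_\pi\,\phi_{\pi,\pi_0}\,\hat\pi_I(\phi_0)=1,\\
\hat c_{\pi,\sigma}\,\phi_{\pi,\sigma}=\phi_{\sigma,\pi}\,\varepsilon(\hat\pi,\hat\sigma),\qquad
\hat\theta_\pi=\theta_{\hat\pi}.
\end{gather*}
Thus the faithful functors $\pi\mapsto\hat\pi$, together with $\phi$ and $\phi_0$, turn $a,l,r$ into identities, $c$ into $\varepsilon$ and $\theta$ into $\theta$. The pentagon and the triangle then follow from Proposition \ref{prop:compose}(iv). The hexagons and the balancing identity follow from Proposition \ref{prop:braiding}.

The base change of a trivialization is a trivialization, and the base change of a localized object is localized. So \eqref{eq:extend}, \eqref{eq:compose} and \eqref{eq:eps} commute with base change. The same holds for $u_\pi$ by Lemma \ref{lem:triv} and for $\theta_\pi$ by Theorem \ref{theo:universal}.
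\end{proof}

We can now settle Conjecture \ref{con:MS}.

\begin{theo}\label{theo:main}
Let $\A$ be any conformal net and let $\gB$ be its C*-algebra. There are a non-degenerate $*$-homomorphism $\delta:\gB\to M(\gB\otimes\gB)$ and unitaries
\[
\Phi\in M(\gB\otimes\gB\otimes\gB),\qquad R\in M(\gB\otimes\gB),\qquad \Theta=e^{2\pi i\bL}\in M(\gB)
\]
with the following properties.
\begin{itemize}
\item[(i)] The algebra $\gB$ is a balanced continuous tensor category. Its tensor correspondence is $\gB\otimes\gB$ with the left action $\delta$, and its unit is $\HH$. The associator, the braiding and the balance are given by $\Phi$, $R$ and $\Theta$. In particular, $\Theta$ is central and, for $b\in\gB$,
\begin{gather*}
\Phi\,(\delta\otimes\id)\delta(b)\,\Phi^*=(\id\otimes\delta)\delta(b),\qquad R\,\delta(b)R^*=\delta^{\mathrm{op}}(b),\\
\delta(\Theta)=R_{21}R\,(\Theta\otimes\Theta).
\end{gather*}
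\item[(ii)] $\Rep(\gB)$ is equivalent to $\Rep(\A)$ as a balanced W*-tensor category. The fusion of two representations $\pi$ and $\sigma$ is unitarily equivalent to the representation $(\pi\otimes\sigma)\circ\delta$ on $\HH_\pi\otimes\HH_\sigma$.
\end{itemize}
\end{theo}

\begin{proof}
The object $\iota\boxtimes\iota$ is a representation of $\A$ on the Hilbert module $\gB\otimes\gB$. By Theorem \ref{theo:universal}, it is a correspondence $\mathcal T$, given by a non-degenerate homomorphism $\delta:\gB\to\LL(\gB\otimes\gB)=M(\gB\otimes\gB)$.

Every $(\E,\pi)$ is the base change of $(\gB,\iota)$ along the correspondence $\E$. So, by Proposition \ref{prop:coherence}, the canonical unitary $\mathcal T\otimes_{\gB\otimes\gB}(\E\otimes\F)\to\E\otimes\F$ identifies its source with $\pi\boxtimes\sigma$. It also identifies the base changes of
\[
\Phi:=a_{\iota,\iota,\iota},\qquad l_\iota,\qquad r_\iota,\qquad R:=c_{\iota,\iota},\qquad \Theta=\theta_\iota
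\]
with the corresponding morphisms $a,l,r,c,\theta$. These five unitaries are adjointable, and they are intertwiners of correspondences by Theorem \ref{theo:universal}. The axioms in Definition \ref{def:ctc} are therefore the identities of Proposition \ref{prop:coherence}, with all objects equal to $\iota$. This proves (i).

Now take all coefficient algebras equal to $\C$. The above identifications show that $\Rep(\gB)$ is the category $\Rep(\A)$ with the structure $(\boxtimes,\pi_0,a,l,r,c,\theta)$. By the proof of Proposition \ref{prop:coherence}, the functor $\pi\mapsto\hat\pi$ is a unitary balanced tensor equivalence onto the category of objects localized in $I$. The latter contains the full subcategory of objects with $\F=\C$, which represents every non-zero object up to unitary equivalence. On this subcategory, \eqref{eq:compose} is the composition of DHR endomorphisms, \eqref{eq:eps} is the statistics operator and $\theta_\rho=e^{2\pi iL_0^\rho}$. This is the usual balanced tensor structure of $\Rep(\A)$, and (ii) follows.
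\end{proof}

\begin{rem}
The description of $\Rep(\A)$ by Connes fusion is equivalent to the one by DHR endomorphisms, see \cite{Gui21,MS26a}. With the opposite convention for the braiding, one replaces $R$ by $R_{21}^*$ and $\Theta$ by $\Theta^*$. The maps $\delta$, $\Phi$ and $R$ depend on $I$ and on the trivializations. The algebra $\gB$ involves no such choice, and Theorem \ref{theo:universal} characterizes it up to Morita equivalence.
\end{rem}

\section{The space of sectors}\label{sec:sectors}

By Theorem \ref{theo:universal}, the sectors of $\A$ are the points of the spectrum $\widehat\gB$, so they carry the Fell topology. We write $\pi\prec\pi'$ for weak containment of representations of $\gB$, and $h_\pi$ for the infimum of the spectrum of $L_0^\pi$.

\begin{cor}\label{cor:sectors}
The following hold for every conformal net.
\begin{itemize}
\item[(i)] If $\pi\prec\pi'$ and $\sigma\prec\sigma'$, then $\pi\boxtimes\sigma\prec\pi'\boxtimes\sigma'$.
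\item[(ii)] The function $\pi\mapsto h_\pi$ is upper semicontinuous on $\widehat\gB$. For every $E$, the set of sectors with $h_\pi\leq E$ is quasi-compact.
\item[(iii)] The union of the spectra of $L_0^\pi$ over all sectors $\pi$ is the spectrum of $\bL$. In particular, it is closed.
\item[(iv)] An irreducible representation $\pi$ maps $\gB$ onto the compact operators if and only if $L_0^\pi$ has finite-dimensional eigenspaces.
\end{itemize}
\end{cor}

\begin{proof}
Weak containment is preserved by spatial tensor products and by composition with the non-degenerate homomorphism $\delta$. This gives (i). The element $b:=e^{-\bL}$ belongs to $\gB$, and $\norm{\pi(b)}=e^{-h_\pi}$. So (ii) follows from \cite[3.3.2 and 3.3.7]{Dix77}. Every non-zero point of the spectrum of $b$ lies in the spectrum of $\pi(b)$ for some irreducible $\pi$, by extension of pure states. This gives (iii). If $\pi$ is irreducible, then $\theta_\pi$ is a scalar, so the spectrum of $L_0^\pi$ is contained in $h_\pi+\mathbb{Z}_{\geq0}$. Now (iv) follows from the definition of $\gB$.
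\end{proof}

\begin{cor}\label{cor:gap}
Suppose that the lowest weights of the non-vacuum sectors are bounded below by a positive number. Then every sector with finite index is an isolated point of $\widehat\gB$. If moreover all sectors have finite index, then
\[
\gB\cong\bigoplus_{\pi\in\widehat\gB}\mathcal K(\HH_\pi),
\]
and for every $E$ only finitely many sectors have $h_\pi\leq E$.
\end{cor}

\begin{proof}
By Corollary \ref{cor:sectors}(iii), $0$ is isolated in the spectrum of $\bL$. So the projection $p$ onto the kernel of $\bL$ belongs to $\gB$. It has rank one in $\pi_0$ and vanishes in all other sectors. Hence $pbp=(\Omega|\pi_0(b)\Omega)p$ for all $b\in\gB$. If $\pi_0\prec\sigma$, then $\sigma(p)\neq0$, and a unit vector in the range of $\sigma(p)$ generates a copy of $\pi_0$.

Let $\pi$ be irreducible with finite index and let $\pi\prec\sigma$. Then $\pi_0\subseteq\overline\pi\boxtimes\pi\prec\overline\pi\boxtimes\sigma$, so $\overline\pi\boxtimes\sigma$ contains $\pi_0$. By Frobenius reciprocity, $\sigma$ contains $\pi$. If $\pi$ were not isolated, then by the separability of $\gB$ it would be weakly contained in a countable direct sum of other sectors, which is a contradiction.

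If all sectors have finite index, then $\widehat\gB$ is discrete. A separable C*-algebra with discrete spectrum is a direct sum of algebras of compact operators. The last assertion follows from Corollary \ref{cor:sectors}(ii).
\end{proof}

\begin{ex}
A completely rational net has finitely many sectors, all with finite index \cite{KLM01}, and only the vacuum has lowest weight $0$. So Corollary \ref{cor:gap} applies, and $\gB$ is the algebra of compact operators considered in \cite{CCHW13}. For a Virasoro net with $c\geq1$, the sectors are the lowest weight representations with $h\geq0$, see \cite{Car04,Wei17}. By Corollary \ref{cor:sectors}(iv), $\gB$ is then a liminal C*-algebra with a continuum of irreducible representations.
\end{ex}

\begin{rem}
We do not know whether $\gB$ is of type I, or nuclear, for every conformal net. Neither property is used above, since all identities in Theorem \ref{theo:main} are proved over maximal tensor products.
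\end{rem}

\end{document}
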